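\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\av}{av}
\newcommand{\dd}{\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\zz}{\mathfrak z}
\newcommand{\cn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sA}{\mathsf A}\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
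\newcommand{\V}{\mathscr V}

\begin{document}
\title[Deconfinement uniformly in the lattice spacing]{Deconfinement uniformly in the lattice spacing for Yang-Mills theory in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D'Angelo and Rejzner observed that a local regulator leaves the Ward identities of a gauge theory intact, once an auxiliary field completes it to a trivial sector. We use a block-spin transformation with a similar property to study $SU(N)$ Yang-Mills theory at finite temperature. In $2+1$ dimensions, we prove that the centre symmetry is spontaneously broken above a temperature which stays finite in physical units as the lattice spacing tends to zero along a geometric sequence. In $3+1$ dimensions, we lower the Borgs-Seiler threshold for the inverse coupling from a multiple of the number of time slices to an arbitrarily small power of it.
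\end{abstract}
\maketitle

\section{Introduction}
Confinement, and its disappearance at high temperature, are among the basic predictions of Yang-Mills theory. Since the work of Polyakov and Susskind \cite{Pol,Sus}, deconfinement has been understood as the spontaneous breaking of the centre symmetry, which multiplies the holonomy around the Euclidean time circle by a central element of the gauge group. In perturbation theory, the breaking is driven by the one-loop potential of Gross, Pisarski, Yaffe and Weiss \cite{GPY,Wei}.

The rigorous theory is set on a $d$-dimensional lattice with $N_t$ time slices and inverse coupling $\beta$. Using infrared bounds, Borgs and Seiler \cite{BS} proved deconfinement for $\beta\geq CN_t$ in three or more space dimensions. Tomboulis and Yaffe \cite{TY} proved it for $SU(2)$ at high temperature by a Peierls argument. These theorems concern the theory with a spatial cut-off. For instance, in $3+1$ dimensions the continuum limit requires $\beta$ to grow only like $\log N_t$, so that the Borgs-Seiler region recedes to infinite physical temperature. As far as we know, it has remained open whether deconfinement survives the removal of the cut-off in any non-Abelian pure gauge theory.

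The difficulty is that the one-loop potential is of order $N_t^{-d}$ per site, and it has to be extracted from the non-linear fluctuations on all shorter scales. This accuracy is not provided by the ultraviolet stability bounds of Balaban \cite{Bal2}, nor by the asymptotics of the free energy found by Chatterjee \cite{Cha}. For recent work at weak coupling on a different, twisted compactification, see \cite{Mis}.

In this paper we answer the question in $2+1$ dimensions. Theorem \ref{thm:main} states that the centre symmetry of Wilson's $SU(N)$ theory is broken whenever $N_t$ is a large power of $3$ and
\begin{equation}\label{eq:range}
C_*N_t\leq\beta\leq N_t^2\quad(d=3)\ ,\qquad N_t^{\varepsilon}\leq\beta\leq N_t^2\quad(d=4)\ ,
\end{equation}
where $C_*$ depends only on $N$, and $\varepsilon>0$ is arbitrary. For $d=3$, the ratio $\beta/N_t$ is the temperature in units of the squared continuum coupling, and the upper bound on $\beta$ holds automatically on fine lattices. The threshold is thus a finite physical temperature, in agreement with the linear growth of the critical $\beta$ seen in simulations \cite{LT}. The order parameter has bounded physical size, and its expectation stays away from zero.

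Our regulator resembles that of D'Angelo and Rejzner \cite{DR}, developed for perturbative flow equations on Lorentzian manifolds. They pair a local, mass-like regulator with a new field, so that it becomes a gauge-fixing term for a sector which does not affect the observables. The effective action then obeys an unmodified symmetry identity, which restricts its form at all scales. Their new field is odd, while ours is a commuting one. Our construction is a block-spin transformation of a familiar kind \cite{Bal1,DHHN}. The exact symmetry is used twice: it excludes a gluon mass along the flow, and it fixes the part of the effective cubic vertex which generates the potential.

We control the flow by integration by parts and reflection positivity, as was done on a single scale for spin systems in \cite{BFLLS,GO}. Giuliani and Ott \cite{GO} suggested bringing reflection positivity into a multiscale scheme. Here it replaces the analysis of large fields, by the following mechanism. A field strength transverse to a plane changes sign under reflection, so reflection positivity prevents it from being both large and slowly varying. On the other hand, the Schwinger-Dyson equation forces a large field to vary slowly. The final step, from a one-loop free energy to long-range order via chessboard estimates, follows the pattern of \cite{TY,BCK}.

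Section \ref{sec:setting} fixes the setting, and section \ref{sec:reg} introduces the regulator sector. In section \ref{sec:flow} we derive the flow of the Schwinger-Dyson equation, and in section \ref{sec:cons} we show that the bounds on the field strength are preserved by it. Section \ref{sec:pot} computes the effective potential, and section \ref{sec:break} contains the main theorem.

\section{Lattice gauge theory at finite temperature}\label{sec:setting}
\subsection{Kinematics}
Let $d\in\{3,4\}$ and $G=SU(N)$, $N\geq2$, with Lie algebra $\g$. Matrices carry the product $\langle X,Y\rangle=\operatorname{Re}\tr X^*Y$, and $\pi$ is the orthogonal projection onto $\g$. For $h\in G$, $\pi(h)$ is the traceless part of $(h-h^{-1})/2$. It is a chart near $1$, and $|h-1-\pi(h)|\leq C|h-1|^2$.

The lattice is $\Z_{N_t}\times\Z_{N_s}^{d-1}$, with $N_s$ even, and time is the direction $0$. A configuration assigns $U_b\in G$ to each oriented link $b=(x,\mu)$, and $U_b^{-1}$ to the reversed link. We write $U(\gamma)$ for the holonomy along a path, and $U_p$ for that around a plaquette. On cochains, $\dd$ is the coboundary, $\nabla$ the componentwise difference, and $\|\cdot\|$ the $\ell^2$ norm. A cochain is \emph{constant} if it is translation invariant. Finite averages are denoted by $\av$.

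\subsection{Dynamics and symmetries}
The expectation $\E$ refers to the probability measure proportional to
\[
\exp\Big(-\frac\beta2\sum_p|U_p-1|^2\Big)\prod_b\dd U_b\ .
\]
It is invariant under gauge transformations, translations and coordinate reflections. It is also invariant under the \emph{centre transformations}, which multiply all temporal links in one time slice by an $N$-th root of unity.

\subsection{Reflection positivity}
A \emph{grid} is a tiling of the spatial torus by equal closed lattice cubes, with an even number in each direction. A \emph{cell} is such a cube times the time circle. The reflections in the faces generate a group $\mathcal R$, acting simply transitively on the cells. For $X\geq0$ depending on the links of one cell, put
\[
\zz(X):=\Big(\E\prod_{\gamma\in\mathcal R}X\circ\gamma\Big)^{1/|\mathcal R|}\ .
\]
Given the links in two opposite planes, the two halves of the torus are independent, with mirror-image laws. The measure is therefore reflection positive, and the \emph{chessboard estimate} \cite{FILS,Bis} holds: for functions $X_\gamma\geq0$ of one cell,
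\begin{equation}\label{eq:chess}
\E\prod_\gamma X_\gamma\circ\gamma\leq\prod_\gamma\zz(X_\gamma)\ .
\end{equation}
Expanding the product shows that $\zz$ is subadditive. Hence the quantities $\cn X_q:=\zz(|X|^q)^{1/q}$ obey the inequalities of Minkowski and H\"older.

\begin{lemma}\label{lem:init}
For large $\beta$, $q\geq\log\beta$ and any grid, $\cn{U_p-1}_q\leq C\sqrt{q/\beta}$.
\end{lemma}
\begin{proof}
By \eqref{eq:chess} we may take cubes of side one. Let $\mathcal T$ be the symmetric transfer operator, whose kernel is the weight of one time slab integrated over the temporal links. It is a positive operator \cite{Lus}. The images of $p$ lie in one slab, and each occurs at most $2^{d-1}$ times. For $X=\exp(2^{-d-1}\beta|U_p-1|^2)$, the product of the images of $X$ with the weight of this slab is at most $1$. Therefore
\[
\E\prod_\gamma X\circ\gamma\leq\frac{\langle1,\mathcal T^{N_t-1}1\rangle}{\tr\mathcal T^{N_t}}\leq\frac1{\|\mathcal T\|}\leq\frac1{\langle1,\mathcal T1\rangle}\leq\beta^{CN_s^{d-1}}\ ,
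\]
where in the last step we restricted all links to $|U_b-1|\leq\beta^{-1/2}$. Thus $\zz(X)\leq\beta^C$, and we conclude using $|U_p-1|^q\leq(Cq/\beta)^{q/2}X$.
\end{proof}

\section{The regulator sector}\label{sec:reg}
\subsection{The regulator and its partner}
The \emph{axial path} between two sites moves first in direction $0$, then in direction $1$, and so on. Let $L$ be odd, and let $b'=(x',\mu)$ be a link of the lattice coarser by a factor $L$, identified with a straight fine path. For $x$ in the cube of $L^d$ sites centred at $Lx'$, let $\gamma_x$ run axially from $Lx'$ to $x$, straight to $x+Le_\mu$, and back along the translate of the first part. Using the smooth average of \cite{MP}, we set
\[
\bar U_{b'}:=\exp\Big(\av_x\pi\big(U(\gamma_x)U(b')^{-1}\big)\Big)U(b')\ .
\]
This map commutes with link reversal, coordinate reflections, coarse translations, complex conjugation, and gauge and centre transformations.

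The local mass term $\sum|\bar U_{b'}-1|^2$ breaks gauge invariance. We complete it by a new $G$-valued link field $V$, and define
\begin{equation}\label{eq:Q}
Q:=\frac1{2g'^2}\sum_{b'}|V_{b'}-\bar U_{b'}|^2=\frac1{2g'^2}\sum_{b'}|\eta_{b'}-1|^2\ ,\qquad\eta_{b'}:=V_{b'}\bar U_{b'}^{-1}\ .
\end{equation}
Given $U$, the field $V$ has density proportional to $e^{-Q}$. The original action is trivially invariant under shifts of $V$, and $Q$ is a gauge-fixing term for this invariance. The $\eta_{b'}$ are independent of each other and of $U$. The law of $U$ is unchanged, and the joint law has all the symmetries just listed.

\subsection{The sequence of scales}
Starting from $U^{(0)}=U$, we iterate the construction with factors $L_k$, and obtain a Markov chain $U^{(0)},\dots,U^{(K)}$. We put
\[
\ell_k:=L_0\cdots L_{k-1}\ ,\qquad n_k:=N_t/\ell_k\ ,\qquad g_k^2:=\ell_k^{4-d}/\beta\ ,
\]
and use $g'=g_{k+1}$ in the step from level $k$ to level $k+1$.

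Throughout, $c$ denotes exponents depending only on $d$. We fix, in this order, an integer $c_*$ large compared with these exponents, an integer $D$ large compared with $c_*$, a large degree $m\geq100$, and a large power of three $C_0$. Constants $C$ may depend on $d,N,D,m$. For $d=4$, $m$ depends on $\varepsilon$.

Assume \eqref{eq:range}, with $N_t$ a power of $3$. For $d=3$, let $L_k$ be the largest power of $3$ not exceeding $g_k^{-1/D}$. For $d=4$, define $L_0$ in the same way and put $L_{k+1}=L_k/C_0$. Let $K$ be the first index with $n_K\leq L_K^{c_*+1}$. Since $N_t\geq g_0^{-1}$, we have $K\geq1$.

For $d=3$, $g_k^2\leq N_t/\beta\leq1/C_*$, and $L_{k+1}$ is comparable with $L_k^{1-1/(2D)}$. For $d=4$ and large $\beta$, we have $L_k\geq\beta^{1/(4D)}$ and $K\leq4D/\varepsilon$. Taking $C_*$, respectively $N_t$, large therefore makes \emph{all} the $L_k$, $k\leq K$, as large as we wish, and gives
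\begin{equation}\label{eq:scales}
L_k^{-2D}\leq g_k\leq L_k^{-D},\quad L_k^{1-1/D}\leq L_{k+1}\leq L_k/C_0\ ,\quad n_k\geq L_k^{c_*}\ .
\end{equation}
Moreover, $\sum_{j\leq k}g_jL_j^3\leq g_k^{1/2}$. The side $N_s$ will be a sufficiently large multiple of $6SN_t$, where $S$ is a power of $3$ fixed in section \ref{sec:break}.

The \emph{shadow} of a link of level $k$ is the set of points at sup-distance at most $(\ell_k-1)/2$ from it, in the original units. It contains the shadows of the links used in its construction. A random variable is \emph{located} in a set if it depends only on links with shadows in that set. Given $U^{(0)}$, variables located in different cells are independent. By conditioning on $U^{(0)}$, the estimate \eqref{eq:chess} and its consequences extend to variables of levels at most $k$, provided that the faces pass through sites of level $k$.

We call such a grid \emph{$k$-admissible} if its side is a power of $3$, which for $k\geq1$ is at least $\ell_{k-1}L_{k-1}^{21}$. By \eqref{eq:scales}, it is then admissible at all lower levels. A bound on $\cn X_q$ at level $k$ is meant for every $k$-admissible grid with a cell containing the set in which $X$ is located. The field bound that we shall propagate is
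\begin{equation}\label{eq:B}
\cn{U^{(k)}_p-1}_{L_k}\leq g_kL_k\qquad\text{for all plaquettes $p$ of level $k$.}
\end{equation}

\subsection{Local coordinates}
We now fix a level and drop its index. Primes refer to the next level, and $V=U^{(k+1)}$. Lift the fields to $\Z^d$, let $t_x$ be the holonomy along the axial path from $0$ to $x$, and set
\[
a_{(x,\mu)}:=g^{-1}\pi(t_xU_{(x,\mu)}t_{x+e_\mu}^{-1})\ ,\quad f:=\dd a\ ,\quad y_{(x',\mu)}:=g'^{-1}\Ad(t_{Lx'})\pi(\eta_{(x',\mu)})\ .
\]
We write $z=(f,y)$, or $z=f$ at the last level. The field $f$ of the configuration translated so that $x$ becomes the origin is called $f^x$, and that of $V$ is called $f'$.

Each computation takes place in a centred box of radius $\rho$, with $L\leq\rho\leq L^{4c_*+4}$. We define
\[
\Lambda:=1+L^{-1}\max\big\{|U_p-1|/g\ ,\ |\eta_{b'}-1|/g'\big\}\ ,
\]
with the maximum taken over the box. We write $Y\prec u$, or $Y=O_\prec(u)$, if $|Y|\leq(\Lambda\log L)^Cu$ pointwise. For deterministic $Y$ the factor $\Lambda$ is omitted. Filling loops with plaquettes gives $|a|\leq C\rho L\Lambda$, and hence $f,y\prec L$. Since $\cn{\eta_{b'}-1}_q\leq Cg'\sqrt q$ and the box has polynomial size, \eqref{eq:B} implies $\cn\Lambda_L\leq3$.

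For a polynomial $P$ in finitely many components of $z$, put
\[
[P]:=\sup_{\|z\|\leq R}|P(z)|\ ,\qquad R:=g^{-1/2}\ .
\]
If the degree is at most $C$, the homogeneous parts of $P$ have norm at most $C[P]$. On the ball of radius $CR$, $P$ is then bounded by $C[P]$, and its gradient by $C[P]/R$.

For a $j$-cochain $u$, let $\sA u$ on a coarse $j$-cell be $L^{(d-4)/2}$ times the sum of $u$ over that cell, averaged over its translates by the centred cube of $L^d$ sites. Then $\dd\sA=\sA\dd$ and $\|\sA\|\leq L^{j-2}$. We put
\[
\sD w:=(\dd w,-\sA w)\ ,\qquad\sC(f,y):=\sA f+\dd y\ ,\qquad\text{so that }\sC\sD=0\ .
\]

Define the gradient $\partial_b$ by $\langle X,\partial_b\Phi\rangle=\frac{\dd}{\dd s}\Phi(e^{sgX}U_b)|_{s=0}$. To a $\g$-valued $1$-cochain $w$ we associate the vector field
\[
X^0_w:=\sum_{b=(x,\mu)}\langle\Ad(t_x^{-1})w_b,\partial_b\rangle\ .
\]
Let $\lambda_w(x')$ be the average of the sums of $w$ along the axial paths from $Lx'$ to the sites of its cube. We obtain $X_w$ by adding to $X_w^0$ the generator of the gauge transformations $\exp(-sg\Ad(t_{Lx'}^{-1})\lambda_w(x'))$ at the sites $Lx'$, acting on $U$ but not on $V$. Divergences are taken with respect to the Haar measure.

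\begin{lemma}[Abelian approximation]\label{lem:ab}
Consider sites and cochains $w$ in the inner half of the box, with $\sup|w|\leq1$. We have
\begin{gather*}
\Ad(t_x)f^x\simeq f(\cdot+x)\ ,\qquad f'\simeq\sC z\ ,\qquad X_wQ\simeq-\langle\sA w,y\rangle\ ,\\
X_wz\simeq\sD w\ ,\qquad X_w^0f\simeq\dd w\ ,\qquad\dv X_w\simeq0\ ,\qquad\dv X^0_w\simeq0\ .
\end{gather*}
Here $\simeq$ means that each component of the difference is $P(z)+O_\prec(g^{m/2})$, for a polynomial $P$ of degree at most $m$ with $[P]\leq\rho^c$ and $P(z)\prec g\rho^c$. The polynomials are equivariant under $\Ad G$ and complex conjugation. In the first line they start at second order, the quadratic coefficients are at most $g\rho^c$, and the remaining terms are $O_\prec(g^2\rho^c)$.
\end{lemma}
\begin{proof}
All these quantities are invariant under gauge transformations which are trivial at the origin, so we may assume $t_x=1$. Then $a_b$ is a sum of at most $d\rho$ components of $f$, and near the identity $U$ and $V$ are recovered from $ga$ and $g'y$ by inverting $\pi$.

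Each quantity is built from at most $\rho^c$ products of at most $\rho^c$ matrices. It therefore equals $g^{-1}H(gz)$ in the first line, $H(gz)$ for $X_wz$ and $X_w^0f$, and $gH(gz)$ for the divergences, where $H$ is holomorphic and bounded by $\rho^c$ on a polydisc of radius $\rho^{-c}$. The bounds follow from Cauchy's estimates for the Taylor polynomial. If $gz$ is outside half of the polydisc, or the fields are outside the chart, then $g\rho^c\Lambda\geq1$, and the bound on the remainder is trivial.

The leading terms are those of an Abelian theory. There $\bar U$ has the potential $g'\sA a-g\,\dd\lambda_a$, and the gauge part of $X_w$ cancels the variation of the second term. This gives the stated values.
\end{proof}

The same proof applies to $g^{-1}\pi$ of any contractible loop of polynomial length based at the origin, and we shall use the lemma in this form too.

\section{Flow equations}\label{sec:flow}
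\subsection{The effective force}
We follow the gradient of the effective action, through the Schwinger-Dyson equation that it satisfies. Put $r=(\log L)^4$, and let $\cO_b$ be the cube of radius $2r$, in the units of the current level, about the midpoint of $b$. The constant $A_0=A_0(d)$ is fixed in Lemma \ref{lem:free}.

\begin{definition}\label{def:force}
An \emph{effective force} at level $k$, of strength $\sigma$ and accuracy $\delta$, consists of the following data.
\begin{enumerate}
\item[(F1)] A symmetric, translation invariant operator $M$ on real $2$-cochains, of range at most $r$, which fixes the constants and obeys $A_0^{-1}\leq M\leq A_0$.
\item[(F2)] Polynomials $I_\mu(f)$ with values in $\g$, of degree at most $m$ and range at most $r$, with $[I_\mu]\leq\sigma$. They are equivariant under $\Ad G$ and complex conjugation, and their linear parts vanish on the constants.
\item[(F3)] Continuous $\g$-valued variables $e_b$ of levels at most $k$, located in $\cO_b$, with $\cn{e_b}_L\leq\delta$, such that
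\begin{equation}\label{eq:SD}
\E[\partial_b\Phi]=\E[(J_b+e_b)\Phi]\ ,\qquad J_{(x,\mu)}:=(\dd^*Mf^x)_{(0,\mu)}+I_\mu(f^x)\ ,
\end{equation}
for every smooth function $\Phi$ of $U^{(k)}$ and of the links of lower levels located outside $\cO_b$.
\end{enumerate}
\end{definition}

By approximation, $\Phi$ need only be bounded and measurable in the variables which are not differentiated. Equivariance implies $I_\mu(0)=0$.

\begin{remark}
The force $J_b$ depends on the field strength alone. This is the form that the unmodified Ward identity takes here, and it leaves no room for a mass term.
\end{remark}

At level $0$, integration by parts produces the force $g_0^{-1}\sum_{p\ni b}\pi(U_p)$, with the plaquettes starting along $b$. Lemmas \ref{lem:init} and \ref{lem:ab} thus give an effective force with $M=1$, $\sigma\leq L_0^c$ and $\delta\leq g_0^{m/4}$.

\subsection{The free flow}
We first separate the fluctuations from the coarse field in the linear theory. Set $\sM=M\oplus1$ and $\|w\|_\cH^2=\|\nabla w\|^2+L^{-2}\|w\|^2$. The localisation by an iterative scheme is borrowed from numerical homogenisation \cite{KY}.

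\begin{lemma}\label{lem:free}
Let $M$ satisfy {\rm(F1)}. There are operators $\sR,\sW,\sH$ of range at most $CL\log^3L$, and an operator $M'$ satisfying {\rm(F1)} at the next level, such that:
\begin{enumerate}
\item[(i)] $\|\sR\|,\|\sH\|\leq C$, $\|\sW\zeta\|_\cH\prec\|\zeta\|$, and $\langle\zeta,z-\sR z\rangle=\langle\sD\sW\zeta,\sM z\rangle$;
\item[(ii)] the maps $(a,y)\mapsto(\sR-\sH\sC)(\dd a,y)$ and $f'\mapsto(\sH f')_y-\dd^*M'f'$ have norm $O(L^{-\infty})$. The subscript $y$ selects the second component.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{An extension operator.} In one dimension, let $h_0$ be the function $\min(1,\max(0,x/L))$, averaged over a centred window of $L$ sites. Its block averages differ from $1_{x'\geq1}$ by finitely many numbers, whose sum vanishes because $h_0(x)+h_0(L-x)=1$. Subtract the corresponding multiples of the translates of a smooth bump, supported in one block and with average one. The result $h$ has block averages $1_{x'\geq1}$, and satisfies $|\nabla^ih|\leq CL^{-i}$ for $i\leq2$ and $\sum_{x'}\nabla h(x-Lx')=1/L$.

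Map the indicator of the site $0$ to $h(\cdot+L)-h$, and that of the link $[0,1]$ to $\nabla h$. Extend by translations, take the $d$-fold tensor product, and multiply by $L^{(4-d)/2}$. The resulting operator $\sE$ has range $CL$, maps constants to constants, and satisfies on $j$-cochains
\[
\sA\sE=1\ ,\qquad\dd\sE=\sE\dd\ ,\qquad\|\sE\|+L\|\nabla\sE\|\leq C_dL^{2-j}\ .
\]

\emph{Closed range.} Clearly $\|\sD w\|\leq C\|w\|_\cH$. Given $w\in\ell^2$, let $w^\perp$ be its projection onto $\ker\dd^*$, so that $\dd w^\perp=\dd w$ and $\|\nabla w^\perp\|=\|\dd w\|$. The cochain $\tilde w=(1-\sE\sA)w^\perp+\sE\sA w$ satisfies $\sD\tilde w=\sD w$. Since $1-\sE\sA$ has range $CL$ and annihilates the constants, Poincar\'e's inequality on cubes of side $CL$ gives
\begin{equation}\label{eq:closed}
\|\tilde w\|_\cH\leq C\|\nabla w^\perp\|+C\|\sA w\|\leq C\|\sD w\|\ .
\end{equation}

\emph{Iteration.} Let $\mathsf G$ be $(\nabla^*\nabla+L^{-2})^{-1}$, with its kernel truncated at distance $CL\log L$. By exponential decay, the truncation changes the quadratic form by at most a factor of two. For a small constant $\theta>0$, the operator $\sT=\theta\,\sD\mathsf G\sD^*\sM$ is self-adjoint for $\langle\cdot,\sM\cdot\rangle$, and $0\leq\sT\leq1$. By \eqref{eq:closed}, $\sT\geq1/C$ on the range of $\sD$. With $\tilde\sE f'=(\sE f',0)$, we define
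\[
\sR:=(1-\sT)^{\lceil\log^2L\rceil}\ ,\qquad\sH:=\sR\tilde\sE\ ,\qquad M':=\tilde\sE^*\sM\sR\tilde\sE\ .
\]
Then $\|\sR\sD\|=O(L^{-\infty})$. Moreover, $1-\sR=\mathsf S\sD\mathsf G\sD^*\sM$ with $\|\mathsf S\|\prec1$, so (i) holds with $\sW=\mathsf G\sD^*\mathsf S^*$. Claim (ii) follows from the identities
\[
(\dd a,y)-\tilde\sE\sC(\dd a,y)=\sD\big(a-\sE(\sA a+y)\big)\ ,\qquad(0,u)=\tilde\sE\dd u-\sD\sE u\ ,
\]
by applying $\sR$ to the first and pairing the second with $\sM\sH f'$.

\emph{Properties of $M'$.} Symmetry, translation invariance and the range are clear. For constant $f'$ we have $\sT\tilde\sE f'=0$, so $M'f'=\sE^*\sE f'=f'$.

The symbol of $M$ is a bounded trigonometric polynomial of degree at most $r$, equal to $1$ at the origin. Hence $\|(M^{\pm1}-1)u\|\leq Cr\|\nabla u\|$. On $2$-cochains, $\|\nabla\sE\|$ and $\|\nabla\sA^*\|$ are $O(L^{-1/2})$. It follows that $\sE^*M\sE$ and $\sC\sM^{-1}\sC^*$ are bounded, for large $L$, by a constant depending only on $d$, and we take this constant as $A_0$. Now $M'\leq\sE^*M\sE\leq A_0$. Finally $\sC\sH=1$, so the Cauchy-Schwarz inequality gives
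\[
\|f'\|^2\leq A_0\langle\sH f',\sM\sH f'\rangle\leq A_0\langle f',M'f'\rangle\ .\qedhere
\]
\end{proof}

\subsection{The interacting flow}
\begin{proposition}\label{prop:flow}
Suppose that at level $k<K$ we have \eqref{eq:B} and an effective force with $\sigma\leq L^{c_*}$. Then there is an effective force at level $k+1$, with
\begin{equation}\label{eq:rec}
\sigma'\leq(\log L)^C\,\frac{R'}R\,(\sigma+L^c)\ ,\qquad\delta'\leq L^c(\delta+g^{m/4})\ .
\end{equation}
\end{proposition}
\begin{proof}
By translation invariance we may take $b'=(0,\mu)$. We work in a box of radius $CL\log^3L$, and write $\bar e$ for the maximum of $|e_b|$ over it. We write $Y\equiv Y'$ if $\E[Y\Phi]=\E[Y'\Phi]$ for all $\Phi$ allowed in (F3) for the link $b'$. Integrating by parts in $V_{b'}$ gives
\[
\E[\partial_{b'}\Phi]=\E[y_{b'}\Phi]\ ,
\]
so the task is to express $y_{b'}$ in terms of $f'$, modulo $\equiv$.

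Let $w(z)$ be a polynomial of degree at most $C$, with values in the $1$-cochains of the inner half of the box, and with $\|w(z)\|_\cH\leq1$ for $\|z\|\leq R$. We claim that
\begin{equation}\label{eq:ibp}
\langle\sD w,\sM z\rangle\equiv P_w(z)+O_\prec\big(L^c(\bar e+g^{m/2})\big)\ ,\qquad[P_w]\prec\sigma+L^c\ ,
\end{equation}
for a polynomial $P_w$ of degree at most $C$.

To prove it, integrate by parts along $X_{w(z)}$ at fixed $V$, including the density $e^{-Q}$ in the test function. For the part $X^0_w$ we use \eqref{eq:SD}. The gauge part produces no force, by gauge invariance. The function $\Phi$ is not differentiated. By Lemma \ref{lem:ab}, the force and $X_wQ$ add up to
\[
\langle\sD w,\sM z\rangle+\sum_{x,\mu}\langle w_{(x,\mu)},I_\mu(f(\cdot+x))\rangle\ ,
\]
up to a polynomial of norm $O_\prec(L^c)$ and an error as in \eqref{eq:ibp}. The divergence of $X_{w(z)}$, which includes the derivatives of $w(z)$, contributes only terms of these last two kinds.

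It remains to bound the sum by $O_\prec(\sigma)$ for $\|z\|\leq R$, without losing a power of $L$. The linear part of $I_\mu$ vanishes on the constants, so we can sum by parts, and its contribution is $O_\prec(\sigma R^{-1}\|\nabla w\|\|f\|)$. The remaining part of $I_\mu(f(\cdot+x))$ is at most $C\sigma R^{-2}\sum_{|p-x|\leq r}|f_p|^2$, and so it contributes $O_\prec(\sigma\sup|w|)$. Since $d\geq3$, the lattice Green's function is bounded and $\sup|w|\leq C\|\nabla w\|$. This proves \eqref{eq:ibp}.

Now let $P$ be a polynomial of degree at most $C$, with $[P]\leq R$. Let $\zeta(z)$ be the average of its gradient over the segment from $\sR z$ to $z$. Lemma \ref{lem:free}(i) gives
\[
P(z)=P(\sR z)+\langle\sD\sW\zeta(z),\sM z\rangle\ ,
\]
with $\|\sW\zeta(z)\|_\cH\prec[P]/R$ on the ball. We apply \eqref{eq:ibp} to the second term. In the first, we replace $\sR z$ by $\sH\sC z$ using Lemma \ref{lem:free}(ii), and then $\sC z$ by $f'$ using Lemma \ref{lem:ab}. The outcome is
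\begin{equation}\label{eq:iter}
P(z)\equiv P(\sH f')+\hat P(z)+O_\prec\big(L^c(\bar e+g^{m/2})\big)\ ,\qquad[\hat P]\prec\frac{\sigma+L^c}R\,[P]\ .
\end{equation}
In particular $[\hat P]\leq g^{1/3}[P]$, and the range has grown by at most $CL\log^3L$.

We apply \eqref{eq:iter} componentwise $m$ times, starting from $P_0=y_{b'}$ and setting $P_{j+1}=\hat P_j$. Then $[P_0]=R$ and $P_m(z)\prec g^{m/4}$. By Lemma \ref{lem:free}(ii),
\[
\sum_{j<m}P_j(\sH f')=(\dd^*M'f')_{b'}+I'_\mu(f')\ ,\qquad[I'_\mu]\prec\sigma+L^c\ .
\]
Since $\|f'\|\prec L^c\leq g^{1/3}R$ in the box, the terms of degree above $m$ are $O_\prec(g^{m/4})$, and we move them into the error. Every operation was equivariant, so $I'_\mu$ is equivariant and has no constant term. Passing to the radius $R'\leq R$ therefore gains a factor $CR'/R$.

The total error $e_{b'}$ is located in $\cO_{b'}$ and is $O_\prec(L^c(\bar e+g^{m/4}))$. As $L'\leq L/C_0$, H\"older's inequality with $\cn\Lambda_L\leq3$ and $\cn{\bar e}_L\leq2\delta$ gives the bound on $\delta'$.

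Lastly, we arrange that the linear part vanishes on the constants. The inversion $\iota:x'\mapsto e_\mu-x'$ preserves the measure and the family of admissible grids, and reverses $b'$. Hence \eqref{eq:SD} also holds with $-\Ad(V_{b'})(J_{b'}+e_{b'})\circ\iota$. By Lemma \ref{lem:ab}, this force has the same form and obeys \eqref{eq:rec}. It has $\iota^*M'\iota^*$ in place of $M'$, and the linear part of $-I'_\mu\circ\iota^*$ in place of that of $I'_\mu$. Since $\iota^*$ fixes the constant $2$-cochains, the average of the two forces satisfies (F1)--(F3).
\end{proof}

\section{Consistency of the field bounds with the flow}\label{sec:cons}
A direct estimate of the coarse plaquettes loses a power of $L$. Reflection positivity removes this loss.

\begin{proposition}\label{prop:bound}
Let $k<K$. Suppose that \eqref{eq:B} holds up to level $k$, and that there is an effective force at level $k$ with $\sigma\leq L^{c_*}$ and $\delta\leq g^3$. Then \eqref{eq:B} holds at level $k+1$.
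\end{proposition}
\begin{proof}
Every coarse plaquette $p$ contains a spatial direction $\mu$. After a translation, its lowest corner is $e_\mu$. Let $\theta$ be the reflection in $x_\mu=0$, and fix a unit vector $\mathsf v\in\g$. We work in the box of radius $3L^{20}$, and put $q=4^{d-1}L'$.

\emph{A variable in the half-space.} Write $U^{(j)}[s,s']$ for the holonomy of level $j$ from $se_\mu$ to $s'e_\mu$, in the units of that level. The product
\[
u:=U^{(0)}[0,1]\;U^{(0)}[1,L_0]\;U^{(1)}[1,L_1]\cdots U^{(k)}[1,L_k]
\]
is located in $x_\mu\geq0$, and hence so is $Z_+:=g'^{-1}\langle\mathsf v,\pi(uV_pu^{-1})\rangle$. We have
\[
|U^{(j)}[0,L_j]-U^{(j+1)}[0,1]|\leq Cg_jL_j^3\Lambda_j\ ,
\]
where $\Lambda_j$ is the variable $\Lambda$ of level $j$. Telescoping gives $\cn{u-V[0,1]}_L\leq Cg^{1/2}$, and likewise for the mirror image.

The plaquette $\theta p$ is $p-3e_\mu$ with the opposite orientation. Lemma \ref{lem:ab} then yields
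\begin{equation}\label{eq:sum}
|Z_++Z_+\circ\theta-\langle\varphi,f\rangle|\leq Y+\bar y\ ,\qquad\varphi:=\sA^*(1_p-1_{p-3e_\mu})\,\mathsf v\ .
\end{equation}
Here $\bar y$ is the sum of $|y_{b'}|$ over eight links, so $\cn{\bar y}_q\leq C\sqrt q$. The letter $Y$ stands, here and below, for non-negative variables located in the box of radius $4L^{20}$, with $\cn Y_q\leq1$.

\emph{The field varies slowly.} The cochain $\varphi$ has $\|\varphi\|\leq2$ and support of radius $CL$, and each of its components has sum zero. Let $\chi$ be the Fourier multiplier $\chi_0(L^5\kappa)$, where $\chi_0$ is an even bump equal to $1$ near $0$. Then $\|\chi\varphi\|_{\ell^1}\leq CL^{1+d/2-5}\leq CL^{-2}$. Put
\[
w_0:=(\dd^*M\dd+\dd\dd^*)^{-1}\dd^*(1-\chi)\varphi\ .
\]
Applying $\dd^*$ to the equation for $w_0$ shows that $\dd^*w_0=0$. Thus $\dd^*M\dd w_0=\dd^*(1-\chi)\varphi$, and $\|\dd w_0\|\leq C$.

The inverted symbol is at least $|\kappa|^2/C$. So the Fourier transforms of $w_0$ and $\chi\varphi$ are bounded by $L^c$, and each derivative costs at most a factor $L^{15}$. Both cochains are therefore $O(L^{-\infty})$ in $\ell^1$ beyond the radius $L^{20}$. Let $w$ be $w_0$ truncated at this radius, and put $Z:=\langle\dd w,Mf\rangle$. As $f=\dd a\prec L$, we obtain $\langle\varphi,f\rangle-Z\prec L^{-1}$.

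By Lemma \ref{lem:ab}, the bounds on $\sigma$ and $\delta$, and $g\leq L^{-D}$,
\[
\Big|\sum_b\langle w_b,\Ad(t_x)(J_b+e_b)\rangle-\dv X^0_w-Z\Big|\leq Y\ ,\qquad|X^0_wZ|\leq C+Y\ .
\]
Let $\Psi\geq0$ be a bounded variable of levels at most $k+1$, located outside the box of radius $4L^{20}$. After integrating out $V$, we can apply \eqref{eq:SD} along $X_w^0$ to $\Psi Z^{q-1}$, and find
\begin{align*}
\E[\Psi Z^q]&\leq\E\big[\Psi\big(qZ^{q-2}(C+Y)+|Z|^{q-1}Y\big)\big]\\
&\leq\tfrac12\E[\Psi Z^q]+\E\big[\Psi\big(C\sqrt q(1+Y)\big)^q\big]\ .
\end{align*}
Together with \eqref{eq:sum}, this gives a variable $\tilde Y\geq0$, located in the same box and not depending on the choice of $\Psi$, such that
\begin{equation}\label{eq:cond}
\E[\Psi\,(Z_++Z_+\circ\theta)^q]\leq\E[\Psi\tilde Y^q]\ ,\qquad\cn{\tilde Y}_q\leq C\sqrt q\ .
\end{equation}

\emph{Reflection.} Choose a $(k+1)$-admissible grid of side $L^{21}$, in the current units, with the origin near the middle of a face in the plane $x_\mu=0$. Put $q_1=2^{d-1}L'$ and $X=\max(Z_+,0)^{q_1}$. Then
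\[
X\cdot X\circ\theta\leq(Z_++Z_+\circ\theta)^{2q_1}\ .
\]
The images of this pair form $2^{d-2}$ families, each consisting of the translates of one pair by the multiples of $2L^{21}$. By H\"older's inequality and symmetry, $\E\prod_\gamma X\circ\gamma$ is at most the expectation of the product of these translates of $(Z_++Z_+\circ\theta)^q$.

Using \eqref{eq:cond}, we replace the factors one at a time by translates of $\tilde Y^q$. We then apply \eqref{eq:chess} to a shifted grid, with the origin near the centre of a cell. There are $2^{1-d}|\mathcal R|$ factors, and so $\zz(X)^{1/q_1}\leq C\sqrt q$.

Letting $\pm\mathsf v$ run over an orthonormal basis gives $\cn{\pi(V_p)}_{q_1}\leq Cg'\sqrt{L'}$. The same bound holds for $V_p-1$. Indeed, the difference is at most $C|V_p-1|^2\prec g^2L^c$, with $\Lambda$ restricted to the cell.

Finally, take any $(k+1)$-admissible grid. The images of a plaquette form $2^{d-1}$ families of translates, with period a multiple of $2L^{21}$. We separate the families by H\"older's inequality, and apply \eqref{eq:chess} to each with a translate of the grid chosen above. This gives $\cn{V_p-1}_{L'}\leq Cg'\sqrt{L'}\leq g'L'$.
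\end{proof}

\begin{proposition}\label{prop:last}
At level $K$ we have \eqref{eq:B}, and an effective force with $\sigma\leq L_K^c$ and $\delta\leq g_K^3$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:init} gives \eqref{eq:B} at level $0$, and we apply Propositions \ref{prop:flow} and \ref{prop:bound} inductively. Fix an exponent $c$ valid in \eqref{eq:rec} and at level $0$.

For $d=3$, we have $R'/R=L^{-1/4}$ and $g'=gL^{1/2}$. By \eqref{eq:scales}, the bounds $\sigma_k\leq L_k^c$ and $\delta_k\leq g_k^{m/4}$ reproduce themselves if $D,m\geq8(c+1)$. No constant depends on the number of steps.

For $d=4$, there are at most $4D/\varepsilon$ steps. Hence $\sigma_k\leq L_k^{c+1}$ and $\delta_k\leq L_0^{(c+1)k}g_0^{m/4}$, which is at most $g_0^3$ for $m$ large in terms of $\varepsilon$.
\end{proof}

\section{The effective potential}\label{sec:pot}
We now work at level $K$ and drop the index, so that $L^{c_*}\leq n\leq L^{c_*+1}$. The \emph{Polyakov loop} $\Omega(x)$ is the holonomy once around the time circle, starting at $x$. For $\Omega\in G$ with eigenvalues $e^{\mathrm i\vartheta_i}$, put $\alpha_{ij}=\vartheta_i-\vartheta_j$ and
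\[
\V(\Omega):=(d-2)\sum_{i\neq j}v(\alpha_{ij})\ ,\qquad v(\alpha):=\int_{\mathbb R^{d-1}}\log\big|1-e^{-|\vec\kappa|+\mathrm i\alpha}\big|\,\frac{\dd\vec\kappa}{(2\pi)^{d-1}}\ .
\]
This is the potential of \cite{GPY,Wei}. It is continuous, and since the integrand is smallest at $\alpha=0$, its global minima are exactly the central elements.

Fix a $K$-admissible grid of side $SN_t$ in the original units, and call its cells \emph{blocks}. We mark an interior site of level $K$ in one block, and its image $x_B$ in every block $B$.

\subsection{Moving the Polyakov loop}
Let $\Omega_0$ be non-central. Choose its eigenvalue angles in an interval of length less than $2\pi$, let $\bar\vartheta$ be their mean, and put $\tau_i=\bar\vartheta-\vartheta_i$. Let $\Omega_s$ have the same eigenvectors and the angles $\vartheta_i+s\tau_i$. Distinct eigenvalues stay distinct for $0\leq s<1$, and $\Omega_1$ is central. We can thus fix $s_1<1$ with
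\[
3\Delta:=\V(\Omega_0)-\V(\Omega_{s_1})>0\ .
\]

Near the conjugacy classes of the $\Omega_s$, $0\leq s\leq s_1$, the spectrum splits into separated clusters. Let $T(\Omega)\in\g$ act as $\mathrm i\tau_i$ on the spectral subspace of the cluster of the $i$-th eigenvalue. Using a cut-off, we extend $T$ to a smooth equivariant map $G\to\g$, which has this form near the closure of an invariant open neighbourhood $\mathcal U$ of the path. Let $\Theta_s$ be the flow of the vector field $T(\Omega)\Omega$.

In $\mathcal U$ the flow shifts the angles with velocities $\tau_i$. Put $\tau_{ij}=\tau_i-\tau_j$, and let $\sum'$ run over the ordered pairs with $\tau_{ij}\neq0$. For these pairs, $\alpha_{ij}$ stays away from $2\pi\Z$. By Weyl's integration formula, the divergence of the vector field and the derivative of $\V$ along it are
\begin{equation}\label{eq:haar}
\dv T=\tfrac12{\sum}'\tau_{ij}\cot\frac{\alpha_{ij}}2\ ,\qquad\dot\V=(d-2){\sum}'\tau_{ij}v'(\alpha_{ij})\ .
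\end{equation}

Choose invariant open neighbourhoods $\cO\Subset\cO'$ of $\Omega_0$, so small that for $0\leq s\leq s_1$ the closure of $\Theta_s\cO'$ lies in $\mathcal U$, and $|\dot\V-\dot\V(\Omega_s)|\leq\Delta$ on it. Let $0\leq\phi\leq1$ be a smooth class function, equal to $0$ on $\cO$ and to $1$ outside $\cO'$. For a constant $\lambda>0$, we set
\[
\phi_s:=\phi\circ\Theta_{-s}\ ,\qquad\Xi_s:=\prod_Be^{-\lambda\phi_s(\Omega(x_B))}\ ,\qquad F(s):=\frac{\log\E\,\Xi_s}{\#\text{blocks}}\leq0\ ,
\]
and we denote by $\E_s$ the normalised expectation weighted by $\Xi_s$. In this section, constants may also depend on these data and on $S$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $s$ and in the volume.

\begin{lemma}\label{lem:force}
If $0\leq s\leq s_1$ and $F(s)\geq1-\lambda$, then
\[
\big|S^{1-d}F'(s)+\dot\V(\Omega_s)\big|\leq\Delta+o(1)\ .
\]
\end{lemma}
\begin{proof}
\emph{Bounds in the weighted measure.} Each plaquette variable and each $e_b$ is located in a cell of some grid whose cells consist of $3^{d-1}$ blocks. For such a variable, \eqref{eq:chess} gives $\E_s|X|^L\leq e^{3^{d-1}\lambda}\cn X_L^L$. Hence, in a box of radius $4n^3$ about any site $x$, we have $\E_s\Lambda^L\leq C^L$ and $\E_s\bar e^{\,L}\leq(Cg^3)^L$.

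In particular, outside an event of probability $e^{-L}$, the Polyakov loops in the box are conjugate to each other up to errors $gn^c$. By \eqref{eq:chess} again, the probability that $\phi_s=1$ at the marked sites of $L$ given blocks is at most $e^{-(\lambda+F(s))L}\leq e^{-L}$. It follows that $\Omega(x)$ is within $gn^c$ of $\Theta_s\cO'$, except with probability $2e^{-L}$. This exceptional event can be ignored for all quantities bounded by a power of $1/g$.

\emph{The derivative as a mean force.} Write $T_x=T(\Omega(x))$. The vector field $g^{-1}\langle T_x,\partial_{(x,0)}\rangle$ moves $\Omega(x)$ along $\Theta_s$, and its divergence is $\dv T(\Omega(x))$. Summed over a time slice, it maps $\Xi_s$ to $-\partial_s\Xi_s$. A block contains $(Sn)^{d-1}$ sites per slice. Applying \eqref{eq:SD} and averaging over the slices, we obtain
\begin{equation}\label{eq:Fprime}
(Sn)^{1-d}F'(s)=\av_x\E_s\big[\dv T(\Omega(x))-g^{-1}\langle T_x,J_{(x,0)}\rangle\big]+O(g^2)\ .
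\end{equation}

Put $\mathcal E_\nu(x)=(Mf^x)_{0\nu}(0)$, for $\nu=1,\dots,d-1$. By Lemma \ref{lem:ab}, the first term of $J_{(x,0)}$ equals the covariant divergence
\[
\sum_\nu\big(\mathcal E_\nu(x)-\Ad(U_{(x-e_\nu,\nu)}^{-1})\mathcal E_\nu(x-e_\nu)\big)\ ,
\]
up to an equivariant quadratic term with coefficients at most $gL^c$, and an error $O_\prec(g^2L^c)$. After pairing with $T_x$ and summing over the torus, the covariant divergence becomes $g\sum_{x,\nu}\langle Y_\nu(x),\mathcal E_\nu(x)\rangle$, where
\[
Y_\nu(x):=g^{-1}\big(T_x-\Ad(U_{(x,\nu)})T_{x+e_\nu}\big)\prec n^c\ .
\]
The analogous temporal difference vanishes identically.

The linear part of $I_0$ is also a sum of differences, with coefficients $O_\prec(\sigma/R)$. The same summation by parts shows that it contributes $O_\prec(g^{3/2}n^c)$. The quadratic part of $I_0$ has coefficients at most $Cg\sigma$, and its higher parts are $O_\prec(g^{3/2}L^c)$.

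The $\Ad$-equivariant bilinear maps $\g\times\g\to\g$ are spanned by the commutator and by the traceless part of $\mathrm i(XY+YX)$. Equivariance under complex conjugation excludes the latter. We conclude that
\begin{multline}\label{eq:mean}
g^{-1}\av_x\E_s\langle T_x,J_{(x,0)}\rangle\\
=\av_x\E_s\Big[\sum_\nu\langle Y_\nu(x),\mathcal E_\nu(x)\rangle+\sum_{p,p'}B_{pp'}\langle T_x,[f^x_p,f^x_{p'}]\rangle\Big]+O(g^{1/2}n^c)\ ,
\end{multline}
where the real numbers $B_{pp'}$ have range $Cr$ and $\sum|B_{pp'}|\leq L^c$.

\emph{The covariance of the charged fields.} Take $x$ as the origin, restrict to $\Omega=\Omega(0)\in\mathcal U$, and diagonalise $\Omega$ measurably. Axial paths start in the time direction, so $t_{x+ne_0}=\Omega t_x$. The matrix entries $a^{ij}$ and $f^{ij}$ are therefore periodic in time up to the phase $e^{\mathrm i\alpha_{ij}}$. For $\kappa=(\omega,\vec\kappa)$, put $\xi_\mu=e^{\mathrm i\kappa_\mu}-1$, and define
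\[
\langle u\rangle_\alpha:=\frac1n\sum_{e^{\mathrm in\omega}=e^{\mathrm i\alpha}}\int_{[-\pi,\pi]^{d-1}}u(\kappa)\,\frac{\dd\vec\kappa}{(2\pi)^{d-1}}\ .
\]

Only the entries with $\tau_{ij}\neq0$ enter \eqref{eq:mean}. This is clear for the commutator term. As for $gY_\nu$, it is the difference of two nearby points on one adjoint orbit, so the other entries of $Y_\nu$ are $O_\prec(gn^c)$. Transport $Y_\nu$ to the origin along the time axis. One step in time conjugates its second term by a plaquette, so that $\nabla_0Y_\nu=-[f_{0\nu},T_0]+O_\prec(gn^c)$. On the entries with $\tau_{ij}\neq0$, the operator $\nabla_0$ has an inverse of norm $O(n)$, and we get
\begin{equation}\label{eq:Y}
Y^{ij}_\nu=\mathrm i\tau_{ij}\nabla_0^{-1}f^{ij}_{0\nu}+O_\prec(gn^c)\ .
\end{equation}

Let $\Gamma:=\dd(\dd^*M\dd+\dd\dd^*)^{-1}\dd^*$. Since $\Gamma M\dd=\dd$, the symbol $\Pi$ of $\Gamma M$ is a projection onto the exact forms $\xi\wedge a$. Fix a pair with $\tau_{ij}\neq0$, and a plaquette $p$. Among the cochains with phase $e^{\mathrm i\alpha_{ij}}$, define $w$ by $w_0=0$ and $w_\nu=\nabla_0^{-1}(\Gamma1_p)_{0\nu}$. Then $\dd w=\Gamma1_p$, and $f^{ij}_p$ is the Hermitian product of $\dd w$ and $Mf^{ij}$ over one period. Since $|\omega|\geq1/(Cn)$, each $\vec\kappa$-derivative of the Fourier transform of $w$ costs at most a factor $n^2$. We may thus truncate $w$ at the spatial radius $n^3$, with an error $O(n^{-\infty})$.

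Put $w$, or $\mathrm iw$, in the entry $ij$, and minus its conjugate in the entry $ji$. The corresponding $X_w^0$, summed over one period, is a vector field on the torus. It moves only spatial links, so it does not differentiate $\Xi_s$, $\Omega$ or the eigenbasis. We apply \eqref{eq:SD} along it, with a component of $f$ as test function. Lemma \ref{lem:ab} and the bounds on $I_\mu$ and $e_b$ give, for any bounded measurable $\psi$ supported in $\mathcal U$,
\begin{equation}\label{eq:cov}
\E_s\Big[\psi(\Omega)\Big(f^{ij}_p\,\overline{f^{ij}_{p'}}-\Gamma_{\alpha_{ij}}(p,p')\Big)\Big]=O\big(g^{1/2}n^c\sup|\psi|\big)\ .
\end{equation}
Here $|p|,|p'|\leq2n$, and $\Gamma_\alpha$ is the kernel of $\Gamma$ on the cochains with phase $e^{\mathrm i\alpha}$.

Let $\mathsf e=e_0\wedge\iota_0$ be the projection onto the components $0\nu$. By \eqref{eq:Y} and \eqref{eq:cov}, the first sum in \eqref{eq:mean} can be replaced by
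\begin{equation}\label{eq:h}
-{\sum}'\tau_{ij}\operatorname{Im}\langle h\rangle_{\alpha_{ij}}\ ,\qquad h:=\frac{\tr(\Pi\,\mathsf e)}{\xi_0}\ .
\end{equation}

\emph{Evaluation of the sums.} Call a symbol $u$ \emph{mild} if $|\partial^ju|\leq L^c|\kappa|^{-j}$ for $j\leq d+1$. If $\alpha$ stays away from $2\pi\Z$, then $\langle u\rangle_\alpha$ differs from the mean of $u$ over the Brillouin zone by $O(L^cn^{-d})$. Indeed, the region $|\kappa|\leq1/(Cn)$ does not enter the sum, and has volume $O(n^{-d})$. By Poisson summation, a smooth dyadic piece at $|\kappa|\sim\varrho\geq1/(Cn)$ contributes $O(L^c\varrho^d(n\varrho)^{-d-1})$ to the difference.

Since $\sum'\tau_{ij}=0$ and $n\geq L^{c_*}$, a mild symbol contributes $o(n^{1-d})$ to a sum like \eqref{eq:h}. The symbol of $\Gamma$ is mild, so \eqref{eq:cov} disposes of the commutator term in \eqref{eq:mean}.

To compute $h$, write an exact form as $f=\xi\wedge a$, with $a=\iota_{\bar\xi}f/|\xi|^2$. Then $\mathsf ef=\xi_0\,e_0\wedge a+a_0\,\xi\wedge e_0$. The last term is exact, so it is fixed by $\Pi$, and it defines a map of rank one with trace $1-|\xi_0|^2/|\xi|^2$. Consequently,
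\[
h=\frac1{\xi_0}-\frac{\bar\xi_0}{|\xi|^2}+\frac{\tr(\Pi\,e_0\wedge\iota_{\bar\xi})}{|\xi|^2}\ .
\]
The symbol of $M$ equals $1$ at the origin. Replacing $\Pi$ by the orthogonal projection $\Pi_1$ onto the exact forms thus changes the last term by a mild symbol. Since $\iota_{\bar\xi}\Pi_1=\iota_{\bar\xi}$, the trace then becomes $(d-1)\bar\xi_0$. Up to a mild symbol, we have found
\[
-\operatorname{Im}h=\tfrac12\cot\frac\omega2+(d-2)\frac{\sin\omega}{|\xi|^2}\ .
\]

For the first term, $\langle\cot(\omega/2)\rangle_\alpha=\cot(\alpha/2)$ exactly. For the second, define $E\geq0$ by $2\cosh E-2=\sum_{\nu\geq1}|\xi_\nu|^2$. Differentiating the logarithm of $\prod_\omega|\xi|^2=2\cosh nE-2\cos\alpha$, and using dominated convergence, we get
\[
\Big\langle\frac{\sin\omega}{|\xi|^2}\Big\rangle_\alpha=\frac12\int\frac{\sin\alpha}{\cosh nE-\cos\alpha}\,\frac{\dd\vec\kappa}{(2\pi)^{d-1}}=n^{1-d}\big(v'(\alpha)+o(1)\big)\ .
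\]
By \eqref{eq:haar}, the expression \eqref{eq:h} equals $\dv T+n^{1-d}(\dot\V+o(1))$. The terms $\dv T$ cancel in \eqref{eq:Fprime}, and $g^{1/2}n^c=o(n^{1-d})$ because $D$ is large. Hence $S^{1-d}F'(s)$ is, up to $o(1)$, an average of $-\dot\V$ over points within $gn^c$ of $\Theta_s\cO'$.
\end{proof}

\begin{remark}
The Haar term $\dv T$ is larger than the potential by a factor $n^{d-1}$. Its cancellation is known from the one-loop computation \cite{Wei}. It persists for the effective force, whose coefficients we never compute, because that force is exactly gauge covariant.
\end{remark}

\subsection{The cost of a non-central holonomy}
\begin{proposition}\label{prop:cost}
Every non-central $\Omega_0$ has an invariant neighbourhood $\cO$ and a number $\Delta>0$ with the following property. For every fixed $S$ and all sufficiently large $L$,
\[
\zz\big(1_{\Omega(x_B)\in\cO}\big)\leq e^{-\Delta S^{d-1}}
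\]
for the grid of blocks.
\end{proposition}
\begin{proof}
Take $\cO$ and $\Delta$ as above, and suppose that the bound fails. Since $\phi=0$ on $\cO$, we then have $F(0)\geq-\Delta S^{d-1}$. Choose
\[
\lambda=2+S^{d-1}\Big(3\Delta+\sup_{0\leq s\leq s_1}|\dot\V(\Omega_s)|\Big)\ .
\]
By Lemma \ref{lem:force} and continuity, $F$ cannot reach the value $1-\lambda$ on $[0,s_1]$. The lemma therefore applies on the whole interval, and integration gives
\[
F(s_1)\geq S^{d-1}\big(-\Delta+3\Delta-\Delta-o(1)\big)>0\ .
\]
This contradicts $F\leq0$.
\end{proof}

\section{Breaking of the centre symmetry}\label{sec:break}
We obtain an observable of the original theory by integrating out the regulator sector:
\[
\mathcal P:=\E\big[N^{-1}\tr\Omega(x_B)\,\big|\,U^{(0)}\big]\ .
\]
This smeared Polyakov loop is smooth and gauge invariant, and $|\mathcal P|\leq1$. It depends only on the links within distance $N_t$ of a temporal line, by a formula which does not involve $N_s$. A centre transformation multiplies it by the corresponding root of unity. We write $\mathcal P_x$ for its spatial translates.

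\begin{theorem}[Deconfinement]\label{thm:main}
Let $N\geq2$, $d\in\{3,4\}$ and $\varepsilon>0$. There are constants $C_*$ and $S$, depending only on $N$ and $d$, such that the following holds. Let $N_t$ be a power of $3$, sufficiently large in terms of $N$ and $\varepsilon$ if $d=4$, and let $\beta$ satisfy \eqref{eq:range}. Then, for every sufficiently large multiple $N_s$ of $6SN_t$,
\begin{equation}\label{eq:lro}
\operatorname{Re}\E\big[\mathcal P\,\overline{\mathcal P_x}\big]\geq\tfrac12
\end{equation}
for all points $x\neq0$ of the spatial torus with coordinates in $2SN_t\Z$. In particular, on $\Z_{N_t}\times\Z^{d-1}$ there are $N$ distinct Gibbs states, permuted by the centre, in which $|\E\mathcal P|^2\geq\frac12$.
\end{theorem}
\begin{proof}
Put $\varsigma_B=N^{-1}\tr\Omega(x_B)$ and $\epsilon_0=1/(10N)$. A block $B$ is \emph{bad of the first kind} if $\varsigma_B$ is at distance at least $\epsilon_0$ from every $N$-th root of unity. It is \emph{bad of the second kind} if $|\varsigma_B-\varsigma_{B'}|\geq\epsilon_0$ for some adjacent block $B'$. Otherwise it is \emph{good}. Let $\zz_0>0$ be a small constant, to be fixed below in terms of $d$.

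The holonomies of the first kind form a compact set without central elements. We cover it by finitely many of the neighbourhoods of Proposition \ref{prop:cost}, which do not depend on $S$. By subadditivity, we can fix $S$ so that the event of the first kind has $\zz\leq\zz_0$ for all large $L$.

The event of the second kind is located in the cell of $3^{d-1}$ blocks centred at $B$. It forces $|U_p-1|\geq1/(CSn^2)$ for one of the at most $CSn^2$ plaquettes on the strips between the marked lines. By \eqref{eq:B}, it has $\zz\leq CSn^2(CSn^2gL)^L\leq\zz_0$ for the grid of such cells, if $L$ is large. We take $C_*$, respectively $N_t$, so large that all the requirements on the $L_k$ are met.

Among any $j$ bad blocks, at least $j/(2\cdot3^{d-1})$ are of the same kind and have positions congruent modulo $3$. By \eqref{eq:chess}, the probability that $j$ given blocks are all bad is therefore at most $2^j\zz_0^{\,j/(2\cdot3^{d-1})}$.

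As $d-1\geq2$, the Peierls argument on the torus applies \cite{FILS,Bis}. If two blocks are not joined by a path of good blocks, then for some $j\geq1$ there is a set of $j$ bad blocks, connected when diagonal steps are allowed, within distance $Cj$ of one of them. There are at most $C_d^j$ candidates for this set. For small $\zz_0$, any two blocks are thus joined by good blocks with probability at least $9/10$.

Along a path of good blocks, the root of unity closest to $\varsigma_B$ cannot change. For the end blocks we then have $\operatorname{Re}\varsigma_B\bar\varsigma_{B'}\geq1-2\epsilon_0\geq9/10$. Since $\varsigma_B$ and $\varsigma_{B'}$ are independent given $U^{(0)}$, this proves \eqref{eq:lro}.

Any limit of the measures as $N_s\to\infty$ is a translation invariant Gibbs state which satisfies \eqref{eq:lro}. Its ergodic components under $(2SN_t\Z)^{d-1}$ are Gibbs states. By the mean ergodic theorem, the average of $|\E\mathcal P|^2$ over the components is at least $\frac12$, so one of them has $|\E\mathcal P|^2\geq\frac12$. Its $N$ images under the centre are distinguished by the phase of $\E\mathcal P$.
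\end{proof}

\section{Conclusions and Outlook}
We have shown that $SU(N)$ Yang-Mills theory in $2+1$ dimensions is deconfined at every temperature above a fixed multiple of the squared coupling, on all sufficiently fine lattices with $N_t=3^j$. Treating the regulator as part of a trivial sector kept the Schwinger-Dyson equation gauge covariant from the cut-off to the thermal scale. This covariance was enough to identify the potential for the Polyakov loop.

The theorem has some limitations. We restricted $N_t$ to powers of $3$ so that the time circle can be divided into equal blocks. The order parameter is smeared, and we make no statement about the thin Polyakov loop. Our bounds are uniform in the lattice spacing, but we do not prove that the lattice measures converge, nor that the theory confines at low temperature.

In $3+1$ dimensions, the threshold $N_t^\varepsilon$ improves on \cite{BS}, but it does not reach the expected order $\log N_t$, and so the continuum question remains open there. The obstacle lies in \eqref{eq:rec}: the error grows by a power of $L$ at each step, and for $d=4$ the coupling does not grow fast enough to compensate. Reaching the logarithmic threshold would require an exponentially accurate effective force.

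\section*{Data statement}
This work involves no data.

\begin{thebibliography}{99}
\bibitem{Bal1} T. Balaban, \emph{Averaging operations for lattice gauge theories}, Commun. Math. Phys. 98 (1985), 17.
\bibitem{Bal2} T. Balaban, \emph{Ultraviolet stability of three-dimensional lattice pure gauge field theories}, Commun. Math. Phys. 102 (1985), 255.
\bibitem{Bis} M. Biskup, \emph{Reflection positivity and phase transitions in lattice spin models}, in Lecture Notes in Math. 1970, Springer (2009), arXiv:math-ph/0610025.
\bibitem{BCK} M. Biskup, L. Chayes and S. A. Kivelson, \emph{Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry}, Ann. Henri Poincar\'e 5 (2004), 1181.
\bibitem{BS} C. Borgs and E. Seiler, \emph{Lattice Yang-Mills theory at nonzero temperature and the confinement problem}, Commun. Math. Phys. 91 (1983), 329.
\bibitem{BFLLS} J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb and T. Spencer, \emph{Lattice systems with a continuous symmetry I}, Commun. Math. Phys. 78 (1980), 281.
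\bibitem{Cha} S. Chatterjee, \emph{The leading term of the Yang-Mills free energy}, J. Funct. Anal. 271 (2016), arXiv:1602.01222.
\bibitem{DR} E. D'Angelo and K. Rejzner, \emph{A Lorentzian renormalisation group equation for gauge theories}, arXiv preprint (March 2023).
\bibitem{DHHN} T. DeGrand, A. Hasenfratz, P. Hasenfratz and F. Niedermayer, \emph{The classically perfect fixed point action for $SU(3)$ gauge theory}, Nucl. Phys. B 454 (1995), 587.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, \emph{Phase transitions and reflection positivity I}, Commun. Math. Phys. 62 (1978), 1.
\bibitem{GO} A. Giuliani and S. Ott, \emph{Low temperature asymptotic expansion for classical $O(N)$ vector models}, arXiv:2302.07299.
\bibitem{GPY} D. J. Gross, R. D. Pisarski and L. G. Yaffe, \emph{QCD and instantons at finite temperature}, Rev. Mod. Phys. 53 (1981), 43.
\bibitem{KY} R. Kornhuber and H. Yserentant, \emph{Numerical homogenization of elliptic multiscale problems by subspace decomposition}, Multiscale Model. Simul. 14 (2016), 1017.
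\bibitem{LT} J. Liddle and M. Teper, \emph{The deconfining phase transition in $D=2+1$ $SU(N)$ gauge theories}, arXiv:0803.2128.
\bibitem{Lus} M. L\"uscher, \emph{Construction of a selfadjoint, strictly positive transfer matrix for Euclidean lattice gauge theories}, Commun. Math. Phys. 54 (1977), 283.
\bibitem{Mis} T. Misumi, \emph{Glueball bound state and mass gap at weak coupling in $SU(2)$ lattice gauge theory on $\mathbb R^2\times T^2$ with 't Hooft flux}, arXiv:2612.00849.
\bibitem{MP} C. Morningstar and M. Peardon, \emph{Analytic smearing of $SU(3)$ link variables in lattice QCD}, Phys. Rev. D 69 (2004), 054501.
\bibitem{Pol} A. M. Polyakov, \emph{Thermal properties of gauge fields and quark liberation}, Phys. Lett. B 72 (1978), 477.
\bibitem{Sus} L. Susskind, \emph{Lattice models of quark confinement at high temperature}, Phys. Rev. D 20 (1979), 2610.
\bibitem{TY} E. T. Tomboulis and L. G. Yaffe, \emph{Finite temperature $SU(2)$ lattice gauge theory}, Commun. Math. Phys. 100 (1985), 313.
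\bibitem{Wei} N. Weiss, \emph{Effective potential for the order parameter of gauge theories at finite temperature}, Phys. Rev. D 24 (1981), 475.
\end{thebibliography}
\end{document}
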